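# List Decoding of Polar-like Codes and Asymptotic Tradeoff among Block Length, Code Rate, Error Probability, and List Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polar codes are used with precoding and list decoding, but their known exponents describe plain successive cancellation. We determine exactly how the list size $L$ changes the exponents that relate block length $N$, code rate $R$, and error probability $P$. The result covers all binary memoryless symmetric channels and all linear precoders, with Arıkan's kernel or a typical larger one.

Quantitatively, let $\mu$ be the scaling exponent of successive cancellation. For fixed $P$ and $1\le\log L\le\sqrt N$, the least gap to capacity obeys, in exponent,
$$\text{Capacity}-R\;\approx\;N^{-1/\mu}\,(\log L)^{-(1-2/\mu)}.$$
Theorem 6 gives the corresponding law for every $P=\exp(-N^\beta)$. In particular, no CRC or convolution improves any exponent when the list has polynomial or quasi-polynomial size. This settles the scaling exponent of list decoding, which Mondelli, Hassani, and Urbanke left open even for constant $L$.

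We also show that PAC codes attain the normal approximation if and only if $\log L/\sqrt N\to\infty$ (Theorem 8).

## I. Introduction

A block code is judged by its length $N$, its rate $R$, and its error probability $P$. A polar code in service has a fourth parameter, the number $L$ of candidates that its decoder carries. This work characterizes the attainable limits of the ratios
$$(\beta,\rho,\lambda)=\Bigl(\frac{\log(-\log P)}{\log N},\ \frac{-\log(I(W)-R)}{\log N},\ \frac{\log\log L}{\log N}\Bigr),$$
where $I(W)$ is the capacity of the channel $W$.

For any code, $(\beta,\rho)$ lies in the triangle $\beta+2\rho\le1$. Arıkan's codes with $L=1$ fill only part of it. With $L=2^N$, any linear code can be decoded optimally, and random codes reach the hypotenuse. The question is what happens in between.

### A. Channel Polarization with a List

The successive cancellation (SC) decoder [Ari09] decides the input bits $u_1,u_2,\dots$ of the polar transform one at a time. The list (SCL) decoder [DS06, TV15] keeps the $L$ likeliest prefixes instead.

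A list is most useful when later frozen bits check earlier message bits. CRC-aided codes [TV15], polar subcodes [TM16], and polarization-adjusted convolutional (PAC) codes [Ari19] are built this way. At short lengths they come very close to the finite-length limits of [PPV10].

### B. The Three Regimes

*1) Error exponent regime.* At a fixed rate, SC decoding gives $\beta=1/2$ [AT09]. Larger kernels give more [KSU10]. We show that, with Arıkan's kernel, a list moves this corner to $(1+\lambda)/2$.

*2) Scaling exponent regime.* At a fixed error probability, SC decoding gives $\rho=1/\mu$. For Arıkan's kernel, $3.579\le\mu\le4.63$ [HAU14, WLVG23], and $\mu\approx3.627$ on erasure channels. Large kernels bring $\mu$ near $2$ [FHMV21, GRY22].

It is shown in [MHU15] that a list of constant size does not change the scaling exponent of MAP decoding. The same is shown for SC decoding on erasure channels with a constant number of helps from a genie. The exponent of SCL decoding is stated there as an open problem. We show that, with the best precoder, $\rho=\lambda+(1-2\lambda)/\mu$ for $\lambda\le1/2$.

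*3) Moderate deviations regime.* Curves joining the two corners were obtained for SC decoding in [GX15, MHU16] and, for general kernels, by Wang and Duursma [WD18]. With ever larger kernels, the whole open triangle is attained [WD21]. We fix the kernel and determine how its curve moves as $\lambda$ grows.

## II. Preliminary

Fix a binary memoryless symmetric channel $W$ with $0<I(W)<1$. Logarithms are binary. Positive constants $c,C$ depend only on $W$ and the kernel and may change between formulas. The length $N$ is always large enough.

### A. Channel Parameters

Send a uniform bit through a symmetric channel $w$. Let $p$ be the posterior probability of the bit that was sent, and let $\iota=-\log p$ be its *self-information*. Put
$$H=\mathbb E\iota=1-I,\quad V=\operatorname{Var}\iota,\quad Z=\mathbb E\,2\sqrt{p(1-p)},\quad T=\mathbb E|2p-1|,\quad \xi=\min(Z,T).$$
Thus $\xi(w)$ is small when $w$ is polarized.

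**Lemma 1.**

(a) $Z^2\le H\le Z$ and $T^2/2\le1-H\le T$.

(b) $\mathbb E2^\iota\le2$ and $\mathbb E2^{\iota/2}\le1+Z$.

(c) $V\ge H(1-H)$ and $\xi/2\le\sqrt V\le C\xi^{1/4}$.

(d) Let $S$ be a sum of $m$ independent copies of $\iota$. For $x\ge1$,
$$\mathbb P\{|S-mH|>C(\sqrt{mx}+x)\}\le2^{-x}.\tag1$$
If $V\ge\eta>0$, $g$ divides $m$, and $m/g\ge C\eta^{-3}$, then
$$\mathbb P\{S>mH+0.1\sqrt{\eta mg}\}\ge4^{-g}.\tag2$$

*Proof.* Part (a) follows from Jensen's inequality and the usual bounds on binary entropy:
$$4q(1-q)\le h_2(q)\le2\sqrt{q(1-q)},\qquad (1-2q)^2/2\le1-h_2(q)\le|1-2q|.$$

Fix an output with posteriors $q\le1/2$ and $1-q$. The conditional mean of $2^\iota$ is at most $2$. That of $2^{\iota/2}$ is $\sqrt q+\sqrt{1-q}\le1+2\sqrt{q(1-q)}$. This gives (b). As $\iota\ge0$, each moment of $\iota$ is bounded by an absolute constant.

For (c), let $q>0$, $a=-\log q$, and $b=-\log(1-q)$. The function $qa-(1-q)b$ is concave on $[0,1/2]$ and vanishes at both ends, so $qa\ge(1-q)b$. Also $a-1\ge1-b\ge0$. Multiplying the two inequalities gives $\mathbb E\,\iota(\iota-1)\ge0$. Hence $V\ge H(1-H)\ge\xi^2/4$.

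For the upper bound, Cauchy–Schwarz gives $V\le\mathbb E\iota^2\le C\sqrt H$ and $V\le\mathbb E(\iota-1)^2\le C\sqrt{\mathbb E|\iota-1|}$. Since $\mathbb E\iota\le1$, we have $\mathbb E|\iota-1|\le2\mathbb E(1-\iota)^+\le3T$.

Formula (1) is Bernstein's inequality, which applies by (b). For (2), split $S$ into $g$ equal groups. By the Berry–Esseen theorem, each group exceeds its mean by more than $0.1\sqrt{\eta m/g}$ with probability at least $1/4$. The groups are independent. ∎

### B. Channel Transformation

An invertible binary $\ell\times\ell$ kernel $G$ turns $w$ into channels $w^{(1)},\dots,w^{(\ell)}$. Here $w^{(i)}$ has input $u_i$, and its output consists of $u_1^{i-1}$ and the noisy version of $uG$.

Let $d_i$ be the least weight of $uG$ subject to $u_1^{i-1}=0$ and $u_i=1$. Note that $d_1=1$. Let $d_i^\perp$ be the least number of coordinates of $uG$ that, together with $u_1^{i-1}$, determine $u_i$. Then
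$$Z(w)^{d_i}\le Z(w^{(i)})\le2^\ell Z(w)^{d_i},\qquad T(w^{(i)})\le2^\ell T(w)^{d_i^\perp}.\tag3$$
The bounds on $Z$ are from [KSU10]. The bound on $T$ is a union bound if $w$ is an erasure channel. It extends to every $w$, because $w$ is a degradation of the erasure channel of capacity $T(w)$.

We assume throughout that *fewer than $\sqrt\ell$ indices have $d_i=1$, and fewer than $\sqrt\ell$ have $d_i^\perp=1$.* Arıkan's kernel has one index of each kind, so it qualifies. A large random kernel typically has $O(\log\ell)$.

### C. Channel Tree

Let $N=\ell^n$. Apply the transformation $n$ times to grow a tree of channels with root $W$. Write $W_t$ for a uniformly random node at depth $t$.

Let $U$ be uniform on $\mathbb F_2^N$, and let $Y$ be the output when $UG^{\otimes n}$ is sent. For an interval $J=[i,j]$, put
$$\iota_J=-\log\mathbb P(U_i^j\mid U_1^{i-1},Y),\qquad h_J=\mathbb E\iota_J.$$
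Both are additive over adjacent intervals.

We identify a node $v$ at depth $t$ with the interval of the $m=\ell^{n-t}$ leaves below it. The recursion of the polar transform says the following. The $N$ channel uses split into $m$ independent blocks, and each block synthesizes one copy of every channel at depth $t$. The bits $U_v$ are an invertible linear image of the inputs of the $m$ copies of $v$. The earlier bits of $U$, together with $Y$, are equivalent to the outputs of these copies.

Consequently $\iota_v$ is a sum of $m$ independent copies of the self-information of $v$. The vector of all $\iota_v$ at depth $t$ is likewise a sum of $m$ i.i.d. vectors.

### D. Construct Code and Communicate

Any binary linear code of length $N$ can be described by checks on $u$. Gaussian elimination brings the checks to the form
$$u_j+(\text{a linear form in }u_1^{j-1})=s_j,\qquad j\in F,$$
as in [TM16]. We call $F$ the *frozen set*. A check that involves only $u_1^j$ is a combination of those with index at most $j$. A prefix $u_1^j$ is *valid* if it passes these checks. The code is a *PAC code* if the checks are $\sum_{i\le j}f_{j-i}u_i=s_j$ for some taps $f_0=1,f_1,f_2,\dots$.

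As usual, the frozen values $s_j$ are uniform and known to both ends, so $U$ is uniform. On a symmetric channel this does not change $P$ for decoders that treat $0$ and $1$ alike.

Write $r_J=|F\cap J|$, and call $r_J-h_J$ the *surplus* of $J$. The total surplus is
$$|F|-NH(W)=N\bigl(I(W)-R\bigr).\tag4$$

The SCL decoder forms all valid one-bit extensions of its current prefixes and keeps the $L$ with the largest $\mathbb P(u_1^j\mid Y)$. At the end it outputs the likeliest survivor. Our converses apply to a wider class of decoders.

**Definition.** A *causal search of size $L$* consists of sets $\mathcal L_1,\dots,\mathcal L_N$ and an estimate $\hat U$. The set $\mathcal L_j$ holds at most $L$ prefixes of length $j$. It is a function of $Y$, private randomness, and the $s_i$ with $i\le j$. The estimate may use $Y$, the randomness, and all the $s_i$. The search *succeeds* if $U_1^j\in\mathcal L_j$ for every $j$ and $\hat U=U$.

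SCL decoding is a causal search, with any path metric.

So is stack decoding with a budget of $L$ steps. The order in which it visits prefixes of length at most $j$ is unaffected by the deeper part of the code. We may therefore let $\mathcal L_j$ be the first $L$ prefixes of length $j$ in that order.

### E. The Exponents of Successive Cancellation

Measure the speed of polarization by
$$\Theta_t=\mathbb E\sqrt{V(W_t)},\qquad \frac1\mu=\liminf_{t\to\infty}\frac{-\log\Theta_t}{t\log\ell}.$$

**Lemma 2.** (a) $\ell^{t/2}\Theta_t$ is nondecreasing in $t$.

Moreover, there is $K=2^{O(\sqrt n)}=N^{o(1)}$ such that the following hold for all $t\le n$.

(b) $\mathbb P\{\xi(W_t)>N^{-4}\}\le K\Theta_t$.

(c) $\mathbb P\{V(W_t)\ge\eta\}\ge c\,\Theta_t$, where $\eta=(4K)^{-2}$.

*Proof.* The self-informations of the children of $w$ add up to that of $\ell$ copies of $w$. Standard deviation is subadditive, so $\sqrt{\ell V(w)}\le\sum_i\sqrt{V(w^{(i)})}$. This is (a).

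For (b) we use a power of $\xi$ as a potential, in the manner of [MHU16]. Let $\alpha=1/\sqrt n$ and $\Phi_t=\mathbb E\,\xi(W_t)^\alpha$. By (3) and the assumption on $G$, there is a constant $\theta<\ell^{-1/2}$ with
$$\frac1\ell\sum_i\xi(w^{(i)})^\alpha\le2^{\ell\alpha}\bigl(\theta+\xi(w)^\alpha\bigr)\,\xi(w)^\alpha.$$
Fix $\epsilon>0$ with $\theta'=\theta+2\epsilon<\ell^{-1/2}$.

- If $\xi(w)^\alpha\le\epsilon$, the left side is at most $\theta'\xi(w)^\alpha$.
- Otherwise it is at most $1\le2\epsilon^{-1/\alpha}\sqrt{V(w)}$, by Lemma 1(c).

Together with (a), this gives
$$\frac{\Phi_{t+1}}{\Theta_{t+1}}\le\theta'\sqrt\ell\;\frac{\Phi_t}{\Theta_t}+2\sqrt\ell\,\epsilon^{-1/\alpha}.$$
Since $\theta'\sqrt\ell<1$, we get $\Phi_t\le C\epsilon^{-1/\alpha}\Theta_t$. Markov's inequality yields (b) with $K=C\epsilon^{-1/\alpha}N^{4\alpha}$.

By (b) and Lemma 1(c),
$$\Theta_t\le C\,\mathbb P\{V(W_t)\ge\eta\}+\sqrt\eta\,K\Theta_t+C/N.$$
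The middle term is $\Theta_t/4$. The last is at most $\Theta_t/4$, because $\Theta_t\ge\Theta_0/\sqrt N$. This proves (c). ∎

By (b), SC decoding of the leaves with $Z\le N^{-4}$ has gap at most $N^{-1/\mu+o(1)}$. Theorem 6 shows that no better exponent is possible. Hence $\mu$ is the scaling exponent of SC decoding. We do not assume that the $\liminf$ is a limit.

For small error probabilities, put
$$\delta(t,D)=I(W)-\mathbb P\{Z(W_t)\le2^{-D}\}.$$
For $0<\beta<1$, let $\rho_{\rm SC}(\beta)$ be the supremum of those $\rho$ for which
$$\delta(t,D_t)\le\ell^{-\rho t+o(t)}\quad\text{for some sequence }D_t\ge\ell^{\beta t-o(t)}.$$
This is the curve attained by ordinary polar codes under SC decoding. It is the curve that [MHU16] and [WD18, Theorem 5] bound from below.

## III. The Mark-Charge-Sum Template

A list of size $L=2^k$ acts as a buffer of $k$ bits. Self-information fills it and frozen bits drain it. If the self-information of a node fluctuates by much more than $k$, the node needs spare frozen bits. When unused, those bits cannot be saved for later nodes. The converse has three steps.

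> **Mark** the nodes, at a suitable depth, whose fluctuations overflow the buffer.
>
> **Charge** each marked node a surplus of several times $k$.
>
> **Sum** the charges. A whole stretch between two marked nodes can cancel only about $k$ of them, however long it is.

The next two lemmas support the charging and the summing. The third shows that SCL decoding is nearly the best causal search.

**Lemma 3.** Consider a causal search of size $2^k$ and an interval $J=[i,j]$. There is a set $\mathcal S$ of at most $2^{r_J+k}$ words that contains $U_J$ whenever the search succeeds. It is determined by $U_1^{i-1}$, $Y$, and the private randomness. Consequently, for every $\gamma$,
$$\mathbb P\{\text{success and }\iota_J>r_J+k+\gamma\}\le2^{-\gamma}.\tag5$$
For $J=[1,N]$, both claims hold with $k=0$.

*Proof.* Given these data, $\mathcal L_j$ depends only on the $r_J$ frozen values in $J$. Take the union over those values and restrict the prefixes to $J$. In the event in (5), $U_J$ is one of at most $2^{r_J+k}$ words, each of conditional probability below $2^{-r_J-k-\gamma}$. For $J=[1,N]$, use $\{\hat U\}$ in place of $\mathcal L_N$. ∎

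**Lemma 4.** Suppose a causal search has size $2^k$, with $k\ge1$, and error probability $P\le1/N$. If $M\ge1$ disjoint intervals each have surplus at least $8k$, then $I(W)-R\ge kM/N$.

*Proof.* The remaining indices form at most $M+1$ intervals. For each such $J$, Lemma 3 and Fano's inequality give $h_J\le1+r_J+k+P|J|$. So the total surplus is at least $8kM-(M+1)(k+1)-1\ge kM$. Now apply (4). ∎

**Lemma 5.** If a code has a causal search of size $L$ with error probability $P$, then SCL decoding with list size $L$ has error probability at most $(N+1)P$.

*Proof.* Given $Y$ and the frozen values up to $j$, the posterior of the prefix is proportional to $\mathbb P(u_1^j\mid Y)$ on valid prefixes. So the $L$ likeliest valid prefixes miss $U_1^j$ with probability at most $P$. Likewise the likeliest valid word differs from $U$ with probability at most $P$. Break ties as the decoder does. If none of these $N+1$ events occurs, the true prefix survives every pruning and is output. ∎

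### A. A Brief History

Bursts of noise were identified as the cost of sequential decoding in [JB67]. The use of a causal order to prove lower bounds is explicit in [Ari96]. That argument is applied to polarized channels in [Mor23], which derives cutoff-rate constraints on PAC codes. In [CP22], the logarithm of the required list size is related to the conditional entropy of the prefix. Formula (5) is a list version of the information-spectrum bound of [VH94].

The new step is to apply such a bound at the depth where fluctuations match $\log L$, and to add the losses across the tree. Two constructions then show that nothing else is lost. One uses the classical random tree code argument. The other uses the pruning and grafting of [WD18], with BCH codes as grafts.

## IV. Main Results: To Interpolate Polar Codes and Random Codes

Call $(\beta,\rho,\lambda)$ *possible* if, for all large $N=\ell^n$, some linear code and causal search satisfy
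$$P\le\min\bigl(\tfrac13,\exp(-N^{\beta-o(1)})\bigr),\qquad I(W)-R\le N^{-\rho+o(1)},\qquad \log L\le N^{\lambda+o(1)}.$$

**Theorem 6.** Let $\beta,\lambda\in[0,1)$. The supremum of the $\rho$ for which $(\beta,\rho,\lambda)$ is possible equals
$$\begin{cases}
\dfrac{1-\beta}2 & \text{if }\beta\le2\lambda-1,\\[2mm]
\lambda-\beta+\dfrac{1-2\lambda+\beta}{\mu} & \text{if }2\lambda-1<\beta\le\lambda,\\[2mm]
(1-\lambda)\,\rho_{\rm SC}\Bigl(\dfrac{\beta-\lambda}{1-\lambda}\Bigr) & \text{if }\beta>\lambda.
\end{cases}$$
The supremum is the same if only SCL decoding is allowed. In the first two cases, PAC codes attain it.

*Proof.* For $\beta\le\lambda$, Section V proves the converse and Section VI constructs the codes. Section VII treats $\beta>\lambda$. ∎

**Corollary 7.** Fix $P\in(0,1/3]$ and $\lambda\in[0,1/2]$. The best exponent of the gap to capacity with $\log L=N^{\lambda+o(1)}$ is $\lambda+(1-2\lambda)/\mu$. If $\log L=N^{o(1)}$, no linear code and no causal search improves on the exponents of ordinary polar codes under SC decoding, in any of the three regimes.

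*Proof.* Put $\beta=0$ for the first claim; the codes of Section VI have $P\to0$. Put $\lambda=0$ for the second. The case of a fixed rate is covered at the end of Section VII. ∎

At $\lambda=1/2$ the threshold can be located without any $N^{o(1)}$ factor. Let $Q$ be the Gaussian tail function.

**Theorem 8.** Use Arıkan's kernel and fix $P\in(0,1)$. Let $\kappa_N$ be the least value of $\sqrt N(I(W)-R)$ over linear codes and causal searches of size $L_N$ with error probability at most $P$. Let $\kappa^*=\sqrt{V(W)}\,Q^{-1}(P)$.

(a) If $\log L_N/\sqrt N\to\infty$, then $\kappa_N\to\kappa^*$. PAC codes under SCL decoding attain this.

(b) If $\log L_N=O(\sqrt N)$, then $\liminf\kappa_N>\kappa^*$.

(c) If $\log L_N=o(\sqrt N)$, then $\kappa_N\to\infty$.

*Proof.* See Section VIII. ∎

## V. Prove the Converse for $\beta\le\lambda$ by the Template

Let $(\beta,\rho,\lambda)$ be possible with $\beta\le\lambda$.

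### A. First choose some constants

Put $k=\max(\log L,N^\lambda)=N^{\lambda+o(1)}$. If $\beta>0$, also put $E=\min(-\log P,N^\beta)=N^{\beta-o(1)}$. Then $\log N\le E\le k$ and $P\le2^{-E}$. Let $g$ be the power of $\ell$ in $(E/4\ell,E/4]$, so that $4^{-g}>2^{1-E}$.

### B. Second charge one node

Let $\beta>0$. Consider a node $v$ with $m$ leaves, where $V(v)\ge\eta$ and $m/g\ge C\eta^{-3}$. By (5),
$$\mathbb P\{\iota_v>r_v+k+E\}\le2^{1-E}<4^{-g}.$$
Comparison with (2) gives
$$r_v-h_v\ge0.1\sqrt{\eta mg}-k-E.\tag6$$

At the root we may take $\eta=V(W)$ and omit $k$. Hence $I(W)-R\ge c\sqrt{E/N}$.

If $\beta=0$, apply (5) at the root with $\gamma=\log N$. Since $P\le1/3$, the central limit theorem gives
$$I(W)-R\ge c/\sqrt N.\tag7$$

In both cases $\rho\le(1-\beta)/2$, the classical bound. This proves the first converse of Theorem 6.

From now on let $2\lambda-\beta<1$, and take $\eta=N^{-o(1)}$ from Lemma 2. At a depth $t$ to be chosen, *mark* the nodes with $V\ge\eta$. Their number is $M\ge c\,\ell^t\Theta_t>0$.

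### C. Third sum the charges when $\beta>0$

Let $m=\ell^{n-t}$ be the least power of $\ell$ that is at least $Ck^2/(\eta^3E)$. Then $m=N^{2\lambda-\beta+o(1)}\le N$.

If $C$ is large enough, (6) applies to every marked node and $0.1\sqrt{\eta mg}\ge10k$. So every marked node has surplus at least $8k$. By Lemma 4,
$$I(W)-R\ge\frac{kM}N\ge\frac{ck\,\Theta_t}m=N^{\beta-\lambda-o(1)}\,\Theta_t.\tag8$$

### D. Fourth sum the charges when $\beta=0$

Fano's inequality is too weak for constant $P$. We compare two independent transmissions instead. The argument only needs the success probability $\sigma=1-P$ to be $N^{-o(1)}$.

Put $k'=k+3\log N$. Let $m=\ell^{n-t}$ be the least power of $\ell$ that is at least $Ck'^2/(\eta^3\sigma^4)$. Call a transmission *regular* if
$$\iota_J\le r_J+k'\ \text{ for all intervals }J,\qquad \iota_{[1,N]}\ge NH(W)-2\sqrt{NV(W)/\sigma}.$$
By (5) and Chebyshev's inequality, this has probability at least $\sigma-1/N-\sigma/4\ge\sigma/2$.

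Take two independent transmissions, with self-informations $\iota$ and $\iota'$. For a marked node, the Berry–Esseen theorem gives
$$\mathbb P\{|\iota_v-\iota'_v|\le16k'\}=O\Bigl(\frac{k'}{\sqrt{\eta m}}+\frac1{\sqrt{\eta^3m}}\Bigr).$$
This is at most $\sigma^2/16$ if $C$ is large enough. By Markov's inequality, the probability that at least half of the marked nodes are this close is at most $\sigma^2/8$. Both transmissions are regular with probability at least $\sigma^2/4$. So there is a regular pair that differs by more than $16k'$ on at least $M/2$ marked nodes.

The same frozen set serves both transmissions. Thus every interval satisfies
$$r_J\ge\max(\iota_J,\iota'_J)-k'=\frac{\iota_J+\iota'_J}2+\frac{|\iota_J-\iota'_J|}2-k'.$$
Sum this over the marked nodes and the stretches around them, at most $3M$ intervals in all. The middle terms contribute at least $4k'M$. Therefore
$$N\bigl(I(W)-R\bigr)\ge k'M-2\sqrt{NV(W)/\sigma}.\tag9$$
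For $P\le1/3$, (7) absorbs the last term. We get $I(W)-R\ge ck'M/N$, which is (8) with $\beta=0$.

### E. Fifth read off the exponent

In both cases $t=t(n)=(1-2\lambda+\beta)n+o(n)$, and (8) gives
$$\Theta_{t(n)}\le N^{-(\rho-\lambda+\beta)+o(1)}.$$
Every large depth $t'$ satisfies $t'\le t(n)\le t'+o(t')$ for some $n$. By Lemma 2(a), $\Theta_{t'}\le\ell^{o(t')}\Theta_{t(n)}$. Hence
$$\frac1\mu\ge\frac{\rho-\lambda+\beta}{1-2\lambda+\beta}.$$
This is the second converse of Theorem 6.

## VI. Prove Achievability for $\beta\le\lambda$ by PAC Codes

### A. First choose a convolution

**Lemma 9.** Fix a frozen set $F$ and numbers $a,b$. Let $\mathcal G$ be the event that
$$\iota_J-r_J\le a\ \text{ for all intervals }J,\qquad \iota_{[i,N]}-r_{[i,N]}\le-b\ \text{ for all }i\notin F.$$
Then some PAC code with frozen set $F$ has SCL error probability at most
$$1-\mathbb P(\mathcal G)+N^22^a/L+N2^{-b}.$$

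*Proof.* Choose the taps $f_1,f_2,\dots$ uniformly and independently of $(U,Y)$. A *rival at time $j$* is a wrong valid prefix of length $j$ that is at least as likely as $U_1^j$. The decoder succeeds if there are fewer than $L$ rivals at each time and none at time $N$.

Condition on $(U,Y)$, and consider the prefixes of length $j$ that first differ from $U$ at index $i$. At most $2^{\iota_{[i,j]}}$ of them are as likely as $U_1^j$.

If $i\in F$, none of them is valid. If $i\notin F$, the discrepancy in a check $j'>i$ is $f_{j'-i}$ plus a function of earlier taps. So each prefix is valid with probability $2^{-r_{[i,j]}}$.

On $\mathcal G$, the expected number of rivals is therefore at most $N2^a$ at each time, and at most $N2^{-b}$ at time $N$. Apply Markov's inequality and fix the best taps. ∎

### B. Second choose the frozen set

Put $E=\lceil N^\beta\log N\rceil$ and $x=3E$. Let $m=\ell^{n-t}$ be the least power of $\ell$ that is at least $EN^{2(\lambda-\beta)}$, or let $m=N$ if that is smaller. Then $E\le m$ and $\sqrt{mE}\le N^{\lambda+o(1)}$.

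Begin with
$$F_0=\{j:\lceil h_{[1,j]}\rceil>\lceil h_{[1,j-1]}\rceil\}.\tag{10}$$
Each index has entropy at most $1$. Hence $|F_0\cap J|$ is within $1$ of $h_J$ for every interval $J$.

Next, *pad* each node $v$ of depth at most $t$ with $\xi(v)>N^{-4}$. That is, freeze $\lceil C\sqrt{|v|x}\rceil$ of its indices outside $F_0$, or all of them if there are fewer. Here $C$ is the constant in (1), and $|v|$ is the number of leaves below $v$.

### C. Third estimate $\iota_J-r_J$

Every node falls under one of four cases. In each, the stated bound fails with probability at most $2^{-x}$.

- The depth exceeds $t$. Then $\iota_v-r_v\le C(\sqrt{mx}+x)+1$, by (1).
- The node received its full padding. Then $\iota_v-r_v\le Cx+1$, by (1).
- The node is entirely frozen, or $T(v)\le N^{-4}$. Then $r_v\ge|v|-2$. Since $\mathbb E2^{\iota_v}\le2^{|v|}$, we have $\iota_v-r_v\le x+2$.
- $Z(v)\le N^{-4}$. Since $\mathbb E2^{\iota_v/2}\le2$, we have $\iota_v\le2x+2$.

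There are at most $2N$ nodes, and every interval is a disjoint union of at most $2\ell n$ nodes. So, except with probability $2N2^{-3E}$, all intervals satisfy $\iota_J-r_J\le a$ for some $a=O(n\sqrt{mE})$.

Finally put $b=4E$, and freeze the last $\lceil a+b\rceil$ indices that are still free. They play the role of a CRC. All of them lie after every remaining free index. Hence $\mathbb P(\mathcal G)\ge1-2N2^{-3E}$.

### D. Fourth estimate the rate

By Lemma 2(b) and then 2(a), the padding at a depth $t'\le t$ uses at most
$$\ell^{t'}K\Theta_{t'}\cdot O\bigl(\sqrt{\ell^{n-t'}E}\bigr)=O\bigl(K\sqrt{NE}\;\ell^{t/2}\Theta_t\bigr)$$
indices. The final $\lceil a+b\rceil$ indices are within a factor $O(n)$ of the same bound, because $\ell^{t/2}\Theta_t\ge\Theta_0$. By (4),
$$I(W)-R\le N^{o(1)}\,\Theta_t\sqrt{E/m}.$$

### E. Fifth we announce the code

Apply Lemma 9 with $\log L=\lceil a\rceil+4E$. We obtain a PAC code with $\log L\le N^{\lambda+o(1)}$ and $P\le2^{-E}$.

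If $\beta\le2\lambda-1$, then $m=N$ and the gap is at most $N^{-(1-\beta)/2+o(1)}$.

Otherwise $m=N^{2\lambda-\beta+o(1)}$ and $\Theta_t\le(N/m)^{-1/\mu+o(1)}$. The gap then has exponent $\lambda-\beta+(1-2\lambda+\beta)/\mu$. This completes the first two cases of Theorem 6.

## VII. Prove the Case $\beta>\lambda$ by Grafting

Put $\beta_0=(\beta-\lambda)/(1-\lambda)$. For a depth $t$ and a threshold $z=2^{-D}\le1/4$, write
$$\pi=\mathbb P\{z<Z(W_t)\le1/4\}.$$
Split $I(W)=\mathbb E\,I(W_t)$ over the three ranges of $Z$. If $Z>1/4$, then $H>1/16$, so $I\le16H(1-H)\le16\sqrt V$. Together with $I\ge1-Z$, this gives
$$\tfrac34\pi-z\le\delta(t,D)\le\pi+16\Theta_t.\tag{11}$$

### A. First prune and graft

Take any $\rho_0$ and sequence $D_t$ admitted in the definition of $\rho_{\rm SC}(\beta_0)$. Put $t=\lceil(1-\lambda)n\rceil$, $m=\ell^{n-t}$, and $D=D_t\ge N^{\beta-\lambda-o(1)}$.

*Recruit* each node of depth at most $t$ that has $Z\le z$ and no recruited ancestor. Freeze every index that lies under no recruited node.

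On the inputs of the copies of each recruited channel, impose the checks of a shortened BCH code that corrects $m$ errors. This takes at most $m\lceil\log(N+1)\rceil$ checks per recruited node.

### B. Second estimate the rate

By (3), the parent of a recruited node has $z<Z\le z^{1/\ell}$. From this parent, follow first children down to depth $t$. Since $d_1=1$, the node reached has
$$z<Z\le2^{\ell n}z^{1/\ell}\le1/4.$$
Each node at depth $t$ is reached from at most $n$ parents. So at most $\ell n\cdot\ell^t\pi$ nodes are recruited.

Every node at depth $t$ with $Z\le z$ is recruited or lies under a recruited node. By (11),
$$I(W)-R\le\delta(t,D)+O(n^2)\,\pi\le N^{-(1-\lambda)\rho_0+o(1)}.$$

### C. Third we announce the code

Decode the recruited nodes from left to right. On entering one, make a hard decision on each of its copies. Keep as a list all words within distance $m$ of these decisions. On leaving the node, use its BCH checks to select one word.

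This is a causal search of size $(N+1)^m$. When the earlier bits are the true ones, the hard decisions err independently, each with probability at most $z$. So the search fails with probability at most $N(Nz)^m$.

By Lemma 5, SCL decoding with $\log L=N^{\lambda+o(1)}$ has $P\le\exp(-N^{\beta-o(1)})$. Thus $(\beta,(1-\lambda)\rho_0,\lambda)$ is possible.

### D. Fourth prove the converse

Let $(\beta,\rho,\lambda)$ be possible. Put $k=\max(\log L,N^\lambda)$ and $E=\min(-\log P,N^\beta)$. Let $m=\ell^{n-t}$ be the power of $\ell$ in $[12k,12\ell k)$. Put
$$D=\frac E{2m}-1=N^{\beta-\lambda-o(1)},\qquad z=2^{-D}.$$
*Mark* the nodes at depth $t$ with $z<Z\le1/4$.

Suppose a marked node $v$ has $r_v+k<m$. Then the set $\mathcal S$ of Lemma 3 always omits some value of $U_v$. Every value has conditional probability at least $\prod_iq_i$, where $q_i$ is the smaller posterior of the $i$th copy. The $q_i$ are independent, and $\mathbb Eq_i\ge Z(v)^2/4$ by Jensen's inequality. Therefore
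$$P\ge\bigl(Z(v)^2/4\bigr)^m>(z^2/4)^m=2^{-E},$$
a contradiction.

So $r_v\ge m-k$, while $h_v\le m/4$. Every marked node thus has surplus at least $8k$. By Lemma 4, either $\pi=0$ or $I(W)-R\ge\pi/(12\ell)$. In both cases $\pi\le N^{-\rho+o(1)}$.

The triple $(\lambda,\rho,\lambda)$ is also possible, so Section V gives $\rho\le(1-\lambda)/\mu$. Hence $\Theta_t\le N^{-\rho+o(1)}$. By (11),
$$\delta(t,D)\le N^{-\rho+o(1)}\qquad\text{at }t=t(n)=(1-\lambda)n+o(n).$$

By (3), $\delta(t+1,D-\ell)\le\delta(t,D)$. Every large depth $t'$ exceeds some $t(n)$ by only $o(t')$, so the estimate extends to all depths. Thus $\rho/(1-\lambda)\le\rho_{\rm SC}(\beta_0)$. This finishes the proof of Theorem 6.

The same argument covers fixed rates. Take $m$ of order $k\log N$ instead. Every node with $Z>z$ has $r_v\ge m-k$, whether marked or not. Hence
$$R\le\mathbb P\{Z(W_t)\le z\}+o(1).\tag{12}$$
For $\lambda=0$, an ordinary polar code under SC decoding attains the right side, up to $o(1)$, with the same $\beta$.

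## VIII. Application: To Approach the Normal Approximation

We prove Theorem 8. Here $\ell=2$, and $H,V$ refer to $W$.

### A. A list that suffices

Let $y\ge1$. Apply (1) with $x=2t+y$ to every node at every depth $t$. All these bounds hold except with probability $2^{1-y}$. An interval uses at most two nodes per depth, so on this event
$$\max_J|\iota_J-h_J|=O\bigl(\sqrt{Ny}+n(n+y)\bigr).$$
Put $B=\lfloor\min(\tfrac14\log L_N,N^{2/3})\rfloor$. Since $B/\sqrt N\to\infty$, the maximum is at most $B/4$ with probability tending to $1$.

Fix $\kappa>\kappa^*$ and start from the set $F_0$ of (10). Unfreeze its first $B$ elements, and call the last of them $j_0$. Then freeze the last $B+\lceil\kappa\sqrt N\rceil$ indices outside $F_0$.

The first half of $[1,N]$ has entropy at least $NH/2$, and the second half has entropy at most $NH/2$. So the two changes take place in different halves.

On the event above, the following hold.

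- Every interval has $\iota_J-r_J\le2B$.
- For a free index $i>j_0$, $\ \iota_{[i,N]}-r_{[i,N]}\le B/4+1-B-\kappa\sqrt N\le-2n$.
- For $i\le j_0$, no frozen index precedes $i$. So $\iota_{[i,N]}-r_{[i,N]}\le\iota_{[1,N]}-NH-\kappa\sqrt N$.

The last quantity exceeds $-2n$ with probability $Q(\kappa/\sqrt V)+o(1)$. Lemma 9 with $a=2B$ and $b=2n$ gives a PAC code with error probability at most $Q(\kappa/\sqrt V)+o(1)<P$. Hence $\limsup\kappa_N\le\kappa^*$.

The inequality $\liminf\kappa_N\ge\kappa^*$ holds for every list size, by (5) at the root and the central limit theorem. This proves (a).

### B. A list that does not

The two children of a channel of entropy $h$ have entropies $h\pm d$, where $0\le d\le h(1-h)$. This is the erasure extreme of information combining [SSZ05]. The mean of $h(1-h)$ over the children is $h(1-h)-d^2\ge\frac34h(1-h)$. With Lemma 1(c),
$$\Theta_t\ge c\,(3/4)^t,\qquad\text{so}\qquad 2^{t/2}\Theta_t\to\infty.\tag{13}$$

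Suppose $\log L_N\le(\Lambda+o(1))\sqrt N$, and suppose $\kappa_N\to\kappa<\infty$ along a subsequence. Fix a depth $t$.

By the central limit theorem, the variables $(\iota_v-h_v)/\sqrt N$ at depth $t$ converge jointly to a centered Gaussian vector $(\Gamma_v)$. Its sum $\Gamma$ has variance $V$. Its standard deviations $\|\Gamma_v\|$ add up to $2^{t/2}\Theta_t$.

The numbers $(r_v-h_v)/\sqrt N$ are bounded below, by (5) and $P<1$. Their sum is $\kappa_N$, so they are also bounded above. Along a further subsequence they converge to numbers $x_v$ with sum $\kappa$. Apply (5), with $\gamma=\log N$, to these nodes and to the root. In the limit,
$$\mathbb P\{\Gamma\le\kappa\ \text{ and }\ \Gamma_v\le x_v+\Lambda\text{ for all }v\}\ge1-P.\tag{14}$$

By (13), we may choose $t$ with $\sum_v\|\Gamma_v\|>\sqrt V$. Then some $\Gamma_v$ is not a nonnegative multiple of $\Gamma$. For this $v$, the event $\{\Gamma\le\kappa,\ \Gamma_v>x_v+\Lambda\}$ has positive probability. So $\mathbb P\{\Gamma\le\kappa\}>1-P$, which means $\kappa>\kappa^*$. This proves (b).

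For (c), take $\Lambda=0$ and let $(\Gamma'_v)$ be an independent copy. With probability at least $(1-P)^2$, both copies lie in the event of (14). In that case
$$\kappa=\sum_vx_v\ge\frac{\Gamma+\Gamma'}2+\frac12\sum_v|\Gamma_v-\Gamma'_v|.$$

Let $\tau=(1-P)^2/4$. Each event $|\Gamma_v-\Gamma'_v|<\tau\|\Gamma_v\|$ has probability at most $\tau$. By Markov's inequality, the last sum is at least $\frac\tau2\sum_v\|\Gamma_v\|$ except with probability $2\tau$. Also $\Gamma+\Gamma'\ge-\sqrt{2V/\tau}$ except with probability $\tau$. Since $3\tau<(1-P)^2$,
$$\kappa\ge\frac\tau4\,2^{t/2}\Theta_t-\sqrt{V/(2\tau)}\qquad\text{for every }t.$$
This contradicts (13) and proves (c).

## IX. Further Implications

### A. Arıkan's Kernel with a Growing List

For Arıkan's kernel, $\rho_{\rm SC}(\beta)>0$ when $\beta<1/2$ [MHU16]. When $\beta>1/2$, the fraction of channels with $Z\le2^{-N^\beta}$ vanishes [AT09]. By Theorem 6 and (12), capacity is approached with a polynomial gap if $\beta<(1+\lambda)/2$, and the rate tends to zero if $\beta>(1+\lambda)/2$.

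With the numerical value $\mu\approx3.627$, the corners on the erasure channel move as follows.

| $\lambda$ | $0$ | $1/8$ | $1/4$ | $3/8$ | $1/2$ |
|---|---|---|---|---|---|
| scaling exponent $1/\rho$ | $3.63$ | $3.01$ | $2.58$ | $2.25$ | $2$ |
| supremum of $\beta$ | $.5$ | $.5625$ | $.625$ | $.6875$ | $.75$ |

In terms of the gap $\varepsilon$, Corollary 7 reads $N(\log L)^{\mu-2}\approx\varepsilon^{-\mu}$. Shortening the code by any power of $1/\varepsilon$ costs a list that is exponential in a power of $1/\varepsilon$.

### B. PAC Codes

Arıkan observed that a PAC code of length $128$ nearly meets the normal approximation [Ari19]. Theorem 8(a) shows that suitable PAC codes meet it asymptotically. Theorem 8(b) shows that list or stack decoding must then examine $2^{\omega(\sqrt N)}$ paths, whatever the convolution and the frozen set.

### C. Flips, Genies, and Permutations

The paths obtained from SC decoding by reversing at most $e$ decisions form a causal search of size $(N+1)^e$. Hence $N^{o(1)}$ flips, or helps from a genie, leave the scaling exponent unchanged on every symmetric channel. The result of [MHU15] concerns constant $e$ on erasure channels.

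With Arıkan's kernel, suppose a decoder runs $N^{o(1)}$ causal searches under different coordinate permutations and selects one of their outputs. If $P\le1/3$, one of the searches succeeds with probability $N^{-o(1)}$, and (9) applies to it. For $\lambda<1/2$, (13) makes the last term of (9) negligible. So the exponent in Corollary 7 bounds such ensembles too.

## X. Future Works

Theorem 6 is exact in the exponent and no finer. The gain of a small list at practical lengths lies inside its $N^{o(1)}$ factors. The theorem also takes $\mu$ and $\rho_{\rm SC}$ as given and does not compute them.

The converse concerns causal searches. It says nothing about belief propagation, which uses all frozen values at once. Nor is it a lower bound on running time for every algorithm: on erasure channels, a list can be stored as an affine space.

For $\log L\sim\Lambda\sqrt N$, Formula (14) is a necessary condition on the second-order rate. It would be interesting to find the exact constant as a function of $\Lambda$.

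## XI. Conclusion

We determined the tradeoff among block length, code rate, error probability, and list size in terms of the tradeoff for successive cancellation. A list of size $L$ absorbs fluctuations of about $\log L$ bits in the channel tree, and larger fluctuations must be paid for in rate. Polynomial lists therefore change no exponent, and the normal approximation is reached exactly when $\log L$ outgrows $\sqrt N$.
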